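\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\htop}{h_{\mathrm{top}}}

\title{Braid condition for Hofer distance and the equator conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Hofer distance between two Hamiltonian diffeomorphisms of the sphere from below in terms of braids. The bound refines the non-displaceability of a torus of Clifford type in complex projective space. We use it to prove that the space of equators has infinite Hofer diameter, that there are Hamiltonian diffeomorphisms of the sphere arbitrarily far from all autonomous ones, and that a Hofer-continuous Calabi quasimorphism for the sphere is not unique.
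\end{abstract}

\maketitle

\section{Introduction}

Let $S=\CP^1$ carry the Fubini--Study form $\omega$ of area $1$, and let $d$ be Hofer's metric on $\Ham(S)$. An {\em equator} is a smooth embedded circle which divides $S$ into two discs of equal area. Any two equators are Hamiltonian isotopic, and one sets
$$
d(L,L')=\inf\{d(\id,\phi)\mid \phi(L)=L'\}.
$$
The {\em equator conjecture} says that this distance is unbounded; see \cite{Kh1}, \cite[Ch.~14]{MS} and \cite{ST}.

The standard equator is both the real projective line and the Clifford torus of $\CP^1$. It is thus the first of the subsets of $\CP^N$ whose non-displaceability Tamarkin proved with sheaves \cite{Ta} (see \cite{Cho,EP2} for Floer-theoretic proofs). Both methods attach to a pair of subsets a module over the Novikov ring, and such modules give lower bounds for the Hofer distance \cite{AI,LZ}. For two equators, however, the spectral norm and the lengths of the finite bars never exceed a fixed constant \cite{KS}, so they cannot detect large distances. The analogous space of diameters of a disc is unbounded \cite{Kh1}. Serraille and Trifa \cite{ST} showed that the conjecture holds unless the link quasimorphisms satisfy certain linear relations.

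We prove the conjecture, together with two other statements which to our knowledge were open.

\smallskip
{\em A. The space of equators has infinite diameter. It contains a quasi-isometric copy of $\ZZ^m$ for every $m$} (Theorem \ref{equators}).

\smallskip
{\em B. For every $R$ there is a Hofer ball of radius $R$ in $\Ham(S)$ whose elements all have topological entropy at least $R$. In particular, the distance to the set of autonomous diffeomorphisms is unbounded} (Theorem \ref{entropy}).

\smallskip
{\em C. There is an infinite-dimensional space of Hofer-Lipschitz homogeneous quasimorphisms on $\Ham(S)$ which vanish on the stabilizer of every equator and on all maps of zero entropy. Hence the Hofer-Lipschitz Calabi quasimorphisms form an infinite-dimensional affine space} (Corollary \ref{calabi}).

\smallskip
The last assertion of B is the case of the sphere in a conjecture of Polterovich and Shelukhin \cite{PS1}; for surfaces of positive genus see \cite{PS1,Kh2,CM}. Statement C answers the uniqueness question left open by Entov and Polterovich \cite{EP1}.

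All three come from one construction. Take $k$ disjoint discs in $S$ of equal area $A>1/(k+1)$. The product of their boundaries is a torus $T$ in $\Sym^k S=\CP^k$, and no $\phi\in\Ham(S)$ displaces $T$. Each point of $T\cap\phi^{-1}T$ is a configuration which $\phi$ takes from the discs back to the discs, so it defines a braid. Let $\Br(\phi)$ be the set of these braids, viewed as mapping classes. Our condition (Theorem \ref{main}) is as follows.

\smallskip
{\em Put $\eta=((k+1)A-1)/(2k-2)$. If at least $n$ half-twists are needed to pass from an element of $\Br(\phi)$ to an element of $\Br(\psi)$, then $d(\phi,\psi)\ge \eta n/k$.}

\smallskip
The reason is simple. The torus $T$ becomes monotone when $\eta$ times the class of the discriminant is added to the symplectic form. A Floer trajectory then spends energy at least $\eta$ at each crossing of the discriminant, and each crossing changes the braid by one half-twist. We may therefore add to the action any function of the braid which changes by at most $\eta$ under a half-twist, and we still have a filtration of the Floer complex. The condition follows on comparing the spectral numbers of the old and the new filtration.

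{\bf Remark.} The torus $T$, the parameter $\eta$ and the non-vanishing of the Floer homology of $T$ are due to Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CHMSS}, following \cite{MaS}; see also \cite{PS2}. The closest predecessor of our condition is Morabito's bound for the Hofer norm by the total linking number of a braid \cite{Mo}. Persistence of braids under Hofer-small perturbations is the subject of \cite{AM}. What is new here is the twisting of the action by a function of the braid which need not be a homomorphism.

{\bf Remark.} Gambaudo and Ghys \cite{GG} transfer quasimorphisms from braid groups to groups of diffeomorphisms by averaging over all configurations, and such averages are related to entropy in \cite{BM}. Averaging gives no control by the Hofer norm. In our construction a minimax takes its place.

The paper is arranged as follows. Section \ref{gen} fixes notation, and Section \ref{cond} contains the braid condition and its proof. In Section \ref{appl} we apply it with $k=4$ and obtain A and B. Section \ref{qm} is needed only for C. The first appendix computes the Floer homology of $T$. The second lists the standard facts of monotone Floer theory that we use.

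\section{Generalities}\label{gen}

\subsection{Hofer's metric}
All Hamiltonians $H:[0,1]\times S\to\RR$ are assumed to have zero mean for each $t$ and to vanish for $t$ near $0$ and $1$. Put $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$. Then $d(\phi,\psi)$ is the infimum of $\|H-H'\|$ over all $H,H'$ generating $\phi,\psi$. This metric is bi-invariant, so
\begin{equation}\label{biinv}
d(\phi_1\cdots\phi_n,\psi_1\cdots\psi_n)\le\sum_i d(\phi_i,\psi_i).
\end{equation}
Every diffeomorphism of $S$ preserving $\omega$ is Hamiltonian.

\subsection{Quasimorphisms}
A real function $q$ on a group is a {\em quasimorphism} if its {\em defect} $\sup|q(gh)-q(g)-q(h)|$ is finite. It is {\em homogeneous} if $q(g^n)=nq(g)$ for all $n\in\ZZ$. A homogeneous quasimorphism is invariant under conjugation, is additive on commuting elements, and vanishes on elements of finite order. For any quasimorphism $q$, the limit $\lim q(g^n)/n$ is a homogeneous one.

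\subsection{Braids}
Fix $k\ge3$ and disjoint smooth closed discs $D_1,\dots,D_k\subset S$ of the same area $A$, where $1/(k+1)<A<1/k$. Put
\begin{equation}\label{eta}
\eta=\frac{(k+1)A-1}{2k-2}>0 .
\end{equation}
Choose interior points $p_i\in D_i$ and disjoint open discs $D_i^+\supset D_i$.

\subsubsection{}
Let $\Gamma_k$ be the group of isotopy classes of orientation-preserving diffeomorphisms of the pair $(S,\{p_1,\dots,p_k\})$. It is generated by the half-twists along arcs joining two marked points, and these are all conjugate \cite{FM}. Let $|\beta|$ be the least number of half-twists and inverse half-twists with product $\beta$. Then $|\beta^{-1}\beta'|$ is a bi-invariant metric on $\Gamma_k$, and {\em Lipschitz} will refer to this metric. A homogeneous quasimorphism $q$ of defect $D$ is Lipschitz with constant $D+|q(\sigma)|$, where $\sigma$ is a half-twist.

\subsubsection{}
Let $X=\Sym^kS$. We identify $X$ with the projective space of binary forms of degree $k$ and denote its complex structure by $J_0$. Let $\Delta\subset X$ be the zero set of the discriminant, a hypersurface of degree $2k-2$. Its complement is the space of unordered configurations of $k$ distinct points. On this complement the sum of the pull-backs of $\omega$ defines a K\"ahler form $\omega_X$. The flow of $H$ acts on $X\setminus\Delta$ as the Hamiltonian flow of
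$$
\Sym H_t(x_1,\dots,x_k)=H_t(x_1)+\dots+H_t(x_k).
$$
Put $P=D_1\times\dots\times D_k$ and $T=\partial D_1\times\dots\times\partial D_k$. Both are subsets of $X\setminus\Delta$.

\subsubsection{}\label{paths}
For $x\in P$ choose a diffeomorphism $g_x$ of $S$ supported in $\bigcup D_i^+$ with $g_x(p_i)=x_i$. It is unique up to isotopy through such maps. If $\phi$ is an orientation-preserving diffeomorphism and $x,\phi(x)\in P$, put
$$
b(\phi,x)=[g_{\phi(x)}^{-1}\,\phi\, g_x]\in\Gamma_k .
$$
A path $\gamma$ in $X\setminus\Delta$ with ends in $P$ extends to an isotopy from $\id$ to some $\phi$, and we put $b(\gamma)=b(\phi,\gamma(0))$. Since $P$ is contractible, this is the usual map from the braid group $\pi_1(X\setminus\Delta)$ to $\Gamma_k$. It depends only on the homotopy class of $\gamma$ among paths with ends in $P$. It takes concatenations to products, and it takes a meridian around a smooth point of $\Delta$ to a half-twist or its inverse.

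For $\phi\in\Ham(S)$ define
$$
\Br(\phi)=\{b(\phi,x)\mid x\in T,\ \phi(x)\in T\}\subset\Gamma_k .
$$
This set is finite, because $b(\phi,\cdot)$ is locally constant on the compact set $T\cap\phi^{-1}T$.

\subsubsection{}
Suppose that $\phi\in\Ham(S)$ permutes the discs $D_i$. Then $b(\phi,\cdot)$ is defined on all of $P$, so it has a single value $\beta$, and $\Br(\phi)=\{\beta\}$. We say that $\phi$ {\em realizes} $\beta$. The map $\phi\mapsto\beta$ is a homomorphism. It is onto: each $\beta$ is represented by a diffeomorphism permuting the discs, and since they have equal areas, Moser's argument makes this diffeomorphism preserve $\omega$.

\section{Braid condition}\label{cond}

This section is devoted to the following result.

\begin{Theorem}\label{main}
For all $\phi,\psi\in\Ham(S)$ there exist $\beta\in\Br(\phi)$ and $\beta'\in\Br(\psi)$ such that
$$
|\beta^{-1}\beta'|\le\frac k\eta\, d(\phi,\psi).
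$$
\end{Theorem}

\subsection{K\"ahler forms on $X$}
Let $V$ be an open neighborhood of $\Delta$ whose closure misses $P$. The next lemma is an explicit variant of the smoothings used in \cite{Pe,CHMSS}.

\begin{Lemma}\label{forms}
For every $\ve>0$ one can construct a K\"ahler form $\Omega_\ve$ on $(X,J_0)$ so that:

1) $\Omega_\ve=\omega_X$ outside a compact subset of $V$;

2) the $\Omega_\ve$-area of a line is $1+(2k-2)\ve$;

3) for any two forms $\Omega_\ve,\Omega_{\ve'}$ given by the construction, and any map $u$ of a compact oriented surface to $X$ with boundary outside $V$,
$$
\int u^*(\Omega_\ve-\Omega_{\ve'})=(\ve-\ve')\,u\cdot\Delta .
$$
\end{Lemma}

\begin{proof}
Write $dd^c=\frac i{2\pi}\partial\bar\partial$. For a non-zero binary form $F=\prod(a_iZ+b_iW)$ put
$$
h(F)=\sum\log(|a_i|^2+|b_i|^2).
$$
This does not depend on the factorization. The function $h$ is continuous and satisfies $h(\lambda F)=h(F)+\log|\lambda|^2$. Away from $\Delta$ it is smooth, with $dd^ch=\omega_X$. Let $c=1+(2k-2)\ve$, let $M>0$, and put
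$$
h_1=h+\ve\log|\disc F|^2,\qquad h_2=c\log\|F\|^2-M .
$$
Then $\rho=h_1-h_2$ is a smooth function on $X\setminus\Delta$ which tends to $-\infty$ at $\Delta$. Take $M$ so large that $\rho>1$ outside a compact subset of $V$. Choose a smooth convex function $f$ with $f(s)=0$ for $s\le-1$ and $f(s)=s$ for $s\ge1$, and set
$$
\Omega_\ve=dd^c(h_2+f(\rho))=f'(\rho)\,\omega_X+(1-f'(\rho))\,c\,\omega_{FS}+f''(\rho)\,d\rho\wedge d^c\rho .
$$
This form equals $c\,\omega_{FS}$ near $\Delta$ and is positive everywhere. Properties 1) and 2) are clear.

The function $g_\ve=f(\rho)-\rho$ vanishes outside a compact subset of $V$, and $\Omega_\ve=\omega_X+dd^cg_\ve$ away from $\Delta$. Near $\Delta$ the difference $g_\ve-g_{\ve'}$ equals $-(\ve-\ve')\log|\disc|^2$ plus a smooth function. By the Poincar\'e--Lelong formula,
$$
\Omega_\ve-\Omega_{\ve'}=dd^c(g_\ve-g_{\ve'})+(\ve-\ve')[\Delta]
$$
as currents with compact support in $V$. This gives 3).
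\end{proof}

From now on $X$ carries the form $\Omega=\Omega_\eta$. The torus $T$ is Lagrangian. The group $\pi_2(X,T)$ has a basis consisting of a line and the $k$ discs $\delta_i\subset P$, where $\delta_i$ is obtained by letting $x_i$ vary in $D_i$ while the other points are fixed. Each $\delta_i$ has Maslov index $2$ and area $A$. A line has Maslov index $2(k+1)$, and its area is $(k+1)A$ by (\ref{eta}). So $T$ is monotone, and the theory recalled in Appendix 2 applies. Let $QH(T)$ be the Floer homology of $T$ over $\ZZ/2$, with product $*$ and unit $e$. The following is proved in Appendix 1.

\begin{Proposition}\label{wide}
1) The unit $e$ is non-zero.

2) If $k$ is even, then for every non-zero homogeneous $a\in QH(T)$ there are homogeneous $u_i,v_i\in QH(T)$ with $e=\sum_i u_i*a*v_i$.
\end{Proposition}

\subsection{Floer trajectories and the discriminant}

\subsubsection{}
Call a Hamiltonian $K:[0,1]\times X\to\RR$ {\em admissible} if it vanishes on $V$. A {\em chord} of $K$ is a trajectory $x:[0,1]\to X$ with both ends on $T$. The flow of $K$ fixes $\overline V$ pointwise, so chords avoid $\overline V$. Each chord therefore has a class $b(x)\in\Gamma_k$. Let $\Br(K)$ be the set of these classes. It is finite, and it is non-empty because $QH(T)\ne0$. Any admissible $K$ is a $C^\infty$-limit of non-degenerate admissible Hamiltonians.

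We use only $\Omega$-compatible almost complex structures which equal $J_0$ on $V$. Every Floer trajectory, and every holomorphic disc with boundary on $T$, meets the open set $X\setminus\overline V$. So the usual transversality is achieved by perturbations in this open set. Spheres have Chern number at least $k+1$ and play no part. With these choices, every solution $u$ counted by a differential, a continuation map or a product is $J_0$-holomorphic on $u^{-1}(V)$. Let $\cE(u)$ be its energy.

\begin{Lemma}\label{key}
1) If $u$ is a Floer or continuation trajectory from $x$ to $y$, then
$$
\cE(u)\ge\eta\,|b(x)^{-1}b(y)|.
$$

2) If $u$ is a solution counted by the product, with inputs $x,y$ and output $z$, then $\cE(u)\ge\eta\,|\beta^{-1}b(z)|$, where $\beta$ is the product of $b(x)$ and $b(y)$ in the order given by concatenation.
\end{Lemma}

\begin{proof}
The ends and the boundary of $u$ lie outside $\overline V$. On $u^{-1}(V)$ the energy density is $u^*\Omega_\eta$, and there $u^*\Omega_\ve\ge0$ for every $\ve>0$. By Lemma \ref{forms},
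$$
\cE(u)\ge\int_{u^{-1}(V)}u^*(\Omega_\eta-\Omega_\ve)=(\eta-\ve)\,u\cdot\Delta .
$$
Letting $\ve\to0$, we get $\cE(u)\ge\eta\,u\cdot\Delta$.

No component of $u^{-1}(V)$ is mapped into $\Delta$, since it would be open and closed in the domain of $u$. So the compact set $u^{-1}(\Delta)$ is finite. Near each of its points, translate $u$ by a small generic vector in an affine chart, cutting off the translation away from that point. The new map has the same boundary and ends. It meets $\Delta$ only at smooth points, transversally and positively, hence at exactly $u\cdot\Delta$ points. The boundary of the compactified domain is thus a product of $u\cdot\Delta$ meridians in $\pi_1(X\setminus\Delta)$. This boundary consists of the chords and of arcs in $T\subset P$. By \ref{paths}, the norms in 1) and 2) are at most $u\cdot\Delta$.
\end{proof}

\subsection{Twisted action}
Let $q:\Gamma_k\to\RR$ be a $1$-Lipschitz function, and let $\cA_K$ be the usual action. For a capped chord $x$ of an admissible $K$ put
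$$
\cA^q_K(x)=\cA_K(x)+\eta\, q(b(x)).
$$
Suppose that $K$ is non-degenerate and that $a\in QH(T)$ is homogeneous and non-zero. Define $c_q(a;K)$ as the least $c$ such that $a$ is represented by a sum of capped chords with $\cA^q_K\le c$. For $q=0$ this is the usual spectral number.

\begin{Proposition}\label{spec}
The number $c_q(a;K)$ does not depend on the almost complex structure. It extends to all admissible $K$ so that:

1) $c_q(a;K')\le c_q(a;K)+\int_0^1\max(K'_t-K_t)\,dt$;

2) $\eta\min_{\Br(K)}q\le c_q(a;K)-c_0(a;K)\le\eta\max_{\Br(K)}q$;

3) $c_q(a;K)=\cA^q_K(x)$ for some capped chord $x$ of $K$.
\end{Proposition}

\begin{proof}
Let $K,K'$ be non-degenerate, and let $u$ be a continuation trajectory from $x$ to $y$. By Lemma \ref{key},
$$
\eta\, q(b(y))-\eta\, q(b(x))\le\eta\,|b(x)^{-1}b(y)|\le\cE(u).
$$
Combining this with (\ref{cont}) we get
$$
\cA^q_{K'}(y)\le\cA^q_K(x)+\int_0^1\max(K'_t-K_t)\,dt .
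$$
The continuation map takes cycles representing $a$ to cycles representing $a$. This proves 1), and for $K=K'$ it proves independence of the almost complex structure. Properties 2) and 3) follow from the definition.

By 1), the function $c_q(a;\cdot)$ extends continuously to all admissible $K$, and 1) persists. Let non-degenerate $K_n$ converge to $K$ in $C^\infty$. Any sequence of chords of the $K_n$ has a subsequence converging to a chord of $K$, and $b$ is eventually constant along it. Hence $\Br(K_n)\subset\Br(K)$ for large $n$, which gives 2). The actions of the cappings of one chord form a coset of $A\ZZ$, so 3) also passes to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
Let $H,H'$ generate $\phi,\psi$. The images of $T$ under the two isotopies fill a compact set $Z\subset X\setminus\Delta$. Choose $V$ with $\overline V\cap(Z\cup P)=\emptyset$. Choose a smooth function $\chi:X\to[0,1]$ which is $0$ on $V$ and $1$ near $Z$. The Hamiltonians $K=\chi\Sym H$ and $K'=\chi\Sym H'$ are admissible, and they move $T$ exactly as $\Sym H$ and $\Sym H'$ do. Hence $\Br(K)=\Br(\phi)$ and $\Br(K')=\Br(\psi)$. Put
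$$
f_q(K)=\eta^{-1}\bigl(c_q(e;K)-c_0(e;K)\bigr).
$$
Since $H_t-H'_t$ has zero mean, the function $K_t-K'_t$ takes values between $k\min(H_t-H'_t)$ and $k\max(H_t-H'_t)$. Applying Proposition \ref{spec} 1) to $c_q$ and to $c_0$, we obtain
\begin{equation}\label{lip}
f_q(K)-f_q(K')\le\frac k\eta\,\|H-H'\| .
\end{equation}

Now let $q$ be the distance to the set $\Br(\psi)$. By Proposition \ref{spec} 2), we have $f_q(K')=0$, while $f_q(K)$ is at least the distance between the finite sets $\Br(\phi)$ and $\Br(\psi)$. It remains to take the infimum over $H,H'$ in (\ref{lip}). \qed

\subsubsection{}
The theorem determines the Hofer cost of a braid up to a bounded factor.

\begin{Corollary}
Let $|\beta|_H$ be the infimum of $d(\id,\phi)$ over all $\phi$ realizing $\beta\in\Gamma_k$. There is a constant $C$ such that $\frac\eta k|\beta|\le|\beta|_H\le C|\beta|$ for all $\beta$.
\end{Corollary}

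\begin{proof}
The lower bound is Theorem \ref{main} with $\psi=\id$. The function $|\cdot|_H$ is subadditive, symmetric and invariant under conjugation. So we can take for $C$ its value on a half-twist.
\end{proof}

\section{Equators in $\CP^1$}\label{appl}

Take $k=4$ and $A=2/9$. Then $\eta=1/54$ and $k/\eta=216$. Let $E$ be the standard equator. Place two of the discs in each open hemisphere, and choose the $D_i^+$ so that they miss a band around $E$.

\subsection{Quasimorphisms on $\Gamma_4$}
We recall some facts about the sphere with four marked points \cite[\S2.2.5]{FM}. Isotopy classes of essential simple closed curves correspond to slopes $a/c\in\mathbb Q\cup\{\infty\}$, and we let $E$ have slope $\infty$. The group $\Gamma_4$ acts on slopes through a surjection $\Gamma_4\to\PSL_2(\ZZ)$. If $\beta$ maps to $\left(\begin{smallmatrix}a&*\\c&*\end{smallmatrix}\right)$, then the geometric intersection number $i(E,\beta E)$ equals $2|c|$. The stabilizer of $\infty$ in $\PSL_2(\ZZ)$ is generated by $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

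Let $\cQ$ be the space of homogeneous quasimorphisms on $\PSL_2(\ZZ)$ which vanish on $U$. We also view its elements as functions on $\Gamma_4$. Homogeneous quasimorphisms on a non-elementary hyperbolic group form an infinite-dimensional space \cite{EF}. As we impose only one linear condition, $\cQ$ is infinite-dimensional.

\begin{Lemma}\label{log}
Let $q\in\cQ$ have defect at most $1$. Then $q$ is $1$-Lipschitz on $\Gamma_4$, and
$$
|q(\beta)|\le2\log_2\max\{1,\,i(E,\beta E)\}.
$$
\end{Lemma}

\begin{proof}
A half-twist fixes a slope, so its image is conjugate to a power of $U$. Thus $q$ vanishes on half-twists and is $1$-Lipschitz.

Let the image of $\beta$ have first column $(a,c)$. If $c=0$, then $q(\beta)=0$. Otherwise multiply on the left by a power of $U$ to arrange $|a|\le|c|/2$, and then by the involution $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. This changes $q$ by at most $2$, and it reduces $|c|$ by a factor of at least $2$. After at most $1+\log_2|c|=\log_2i(E,\beta E)$ such steps we reach $c=0$.
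\end{proof}

\begin{Lemma}\label{length}
Let $q\in\cQ$ have defect at most $1$, and let $\beta\in\Br(\psi)$.

1) If $\psi(E)=E$, then $q(\beta)=0$.

2) In general, $|q(\beta)|\le2\log_2\bigl(1+C\operatorname{length}\psi(E)\bigr)$, where $C$ does not depend on $\psi$.
\end{Lemma}

\begin{proof}
Write $\beta=[g_{\psi(x)}^{-1}\psi g_x]$. Both $g_x$ and $g_{\psi(x)}$ are the identity on the band around $E$. If $\psi(E)=E$, then $\beta$ fixes the class of $E$, and 1) follows from Lemma \ref{log}.

Let $E_s$, $|s|<\delta$, be the circles of latitude in the band. They are all isotopic to $E$ in the complement of the marked points, so
$$
i(E,\beta E)\le\#\bigl(E_s\cap g_{\psi(x)}^{-1}\psi(E)\bigr)=\#\bigl(E_s\cap\psi(E)\bigr).
$$
By the coarea formula, the average over $s$ of the right-hand side is at most $C\operatorname{length}\psi(E)$. Now apply Lemma \ref{log}.
\end{proof}

\subsection{The space of equators}

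\begin{Theorem}\label{equators}
1) Let $\phi$ realize $\beta\in\Gamma_4$, and let $q\in\cQ$ have defect at most $1$. Then
$$
d(E,\phi^n(E))\ge\frac{|q(\beta)|}{216}\,|n|\qquad(n\in\ZZ).
$$
In particular, the space of equators has infinite diameter.

2) For every $m$, the space of equators contains a quasi-isometrically embedded copy of $\ZZ^m$.
\end{Theorem}

\begin{proof}
1) Let $\theta\in\Ham(S)$ satisfy $\theta(E)=\phi^n(E)$. Then $\psi=\theta^{-1}\phi^n$ preserves $E$, and $d(\phi^n,\psi)=d(\id,\theta)$. We have $\Br(\phi^n)=\{\beta^n\}$. By Theorem \ref{main}, there is $\beta'\in\Br(\psi)$ with $|\beta^{-n}\beta'|\le216\,d(\id,\theta)$. Since $q$ is $1$-Lipschitz and $q(\beta')=0$, we get $|n\,q(\beta)|\le216\,d(\id,\theta)$. Every $\beta$ is realized and $\cQ\ne0$, so the diameter is infinite.

2) Choose linearly independent $q_1,\dots,q_m\in\cQ$ of defect at most $1$. Choose $\beta_1,\dots,\beta_m\in\Gamma_4$ for which the matrix $(q_i(\beta_j))$ is invertible, and let $\phi_j$ realize $\beta_j$. For $\mathbf n\in\ZZ^m$ put $\phi_{\mathbf n}=\phi_1^{n_1}\cdots\phi_m^{n_m}$ and $L_{\mathbf n}=\phi_{\mathbf n}(E)$. By (\ref{biinv}),
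$$
d(L_{\mathbf n},L_{\mathbf n'})\le\sum_j|n_j-n'_j|\,d(\id,\phi_j).
$$
Part 1), applied to $\phi_{\mathbf n}^{-1}\phi_{\mathbf n'}$, gives for each $i$
$$
216\,d(L_{\mathbf n},L_{\mathbf n'})\ge\Bigl|\sum_j(n'_j-n_j)\,q_i(\beta_j)\Bigr|-2m .
$$
These two inequalities prove the claim.
\end{proof}

\subsection{Entropy and autonomous maps}

\begin{Theorem}\label{entropy}
Let $\phi$ realize $\beta\in\Gamma_4$, and let $q\in\cQ$ have defect at most $1$. Then for every $\psi\in\Ham(S)$,
$$
|q(\beta)|\le216\,d(\phi,\psi)+3\,\htop(\psi).
$$
Consequently, for every $R$ there is a Hofer ball of radius $R$ on which $\htop\ge R$.
\end{Theorem}

\begin{proof}
By Theorem \ref{main} and (\ref{biinv}), for each $n\ge1$ there is $\beta_n\in\Br(\psi^n)$ with $|\beta^{-n}\beta_n|\le216\,n\,d(\phi,\psi)$. Lemma \ref{length} now gives
$$
n\,|q(\beta)|\le216\,n\,d(\phi,\psi)+2\log_2\bigl(1+C\operatorname{length}\psi^n(E)\bigr).
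$$
Yomdin's theorem \cite{Yo} says that $\limsup\frac1n\log\operatorname{length}\psi^n(E)\le\htop(\psi)$ for a $C^\infty$ map $\psi$. Divide by $n$, let $n\to\infty$, and note that $2/\log2<3$. For the last assertion choose $\beta$ with $|q(\beta)|\ge219R$.
\end{proof}

A flow on a closed surface has zero entropy \cite{Yg}. So for $R>0$ these balls contain no autonomous map.

\section{Quasimorphisms on $\Ham(S)$}\label{qm}

We return to the general setting of Section \ref{gen} and assume that $k$ is even.

\begin{Theorem}\label{extension}
Let $q$ be a $1$-Lipschitz homogeneous quasimorphism on $\Gamma_k$. There is a homogeneous quasimorphism $\mu_q$ on $\Ham(S)$ such that:

1) $|\mu_q(\phi)-\mu_q(\psi)|\le\frac k\eta\, d(\phi,\psi)$;

2) $\mu_q(\phi)=q(\beta)$ if $\phi$ realizes $\beta$;

3) $|\mu_q(\psi)|\le\liminf_{n\to\infty}\frac1n\max_{\Br(\psi^n)}|q|$.
\end{Theorem}

\subsection{Proof of Theorem \ref{extension}}
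We follow the scheme of \cite{EP1}, with the twisted action in place of the usual one. Let $D$ be the defect of $q$. We write $K\#K'$ for the concatenation of two Hamiltonians, and $\overline K_t=-K_{1-t}$.

\subsubsection{Invariance}\label{inv}
Consider a continuous family of admissible Hamiltonians with the same action spectrum and the same set $\Br$. By Proposition \ref{spec}, the number $c_q(a;\cdot)$ varies continuously in a set of measure zero, so it is constant along the family. This applies to three kinds of families:

--- reparametrizations of time;

--- the insertion of a path followed by its reverse, where the inserted path grows from a constant one;

--- the linear interpolation between two cut-offs $\chi\Sym H$ as in \ref{proofmain}.

\noindent
In each case the capped chords correspond bijectively, with the same actions and the same classes $b$.

Next, data admissible for $V$ are admissible for any smaller neighborhood, and they give the same Floer equations. The actions agree by Lemma \ref{forms} 3). We use this to identify the algebras $QH(T)$ and the numbers $c_q$ for all small $V$. Thus $c_q(H):=c_q(e;\chi\Sym H)$ depends only on $H$.

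\subsubsection{Triangle inequality}
In the situation of Lemma \ref{key} 2) we have
$$
\eta\, q(b(z))\le\eta\, q(b(x))+\eta\, q(b(y))+\eta D+\cE(u).
$$
Combine this with (\ref{prod}), and let the perturbations there tend to zero. For admissible $K,K'$ vanishing near $t=0,1$, and for $a*a'\ne0$, we obtain
\begin{equation}\label{tri}
c_q(a*a';K\#K')\le c_q(a;K)+c_q(a';K')+\eta D .
\end{equation}

\subsubsection{Duality}
We claim that there is a constant $C$ such that for all $H$
\begin{equation}\label{dual}
c_q(H)+c_q(\overline H)\le C .
\end{equation}

Let $K$ be admissible and non-degenerate, and let it vanish near $t=0,1$. Reversing a capped chord negates its action and inverts its class $b$. Since $q$ is homogeneous, reversal negates $\cA^q$. Put $c=c_q(e;\overline K)$. A cycle representing $e$ does not lie in the span of the boundaries and of the capped chords with $\cA^q_{\overline K}<c$. So there is a linear functional on $CF_k(\overline K)$ which vanishes on this span and not on that cycle. Under duality it is a cycle in $CF_0(K)$, with non-zero class $a$, which involves only capped chords with $\cA^q_K\le-c$. Hence
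$$
c_q(a;K)\le-c_q(e;\overline K).
$$

Write $e=\sum u_i*a*v_i$ as in Proposition \ref{wide}, omitting zero terms. The number $c_q$ of a sum of classes is at most the largest of their numbers. By (\ref{tri}) and \ref{inv},
$$
c_q(e;K)\le c_q(a;K)+\max_i\bigl(c_q(u_i;0)+c_q(v_i;0)\bigr)+2\eta D .
$$
The group $QH_0(T)$ is finite. Fixing the $u_i,v_i$ once for each $a$, we get a bound for $c_q(e;K)+c_q(e;\overline K)$ which is independent of $K$. Inequality (\ref{dual}) follows by continuity.

\subsubsection{End of the proof}
By \ref{inv}, (\ref{tri}) and (\ref{dual}),
$$
c_q(H)=c_q(H\#H'\#\overline{H'})\le c_q(H\#H')-c_q(H')+C+\eta D .
$$
Together with (\ref{tri}), this shows that $c_q$ is additive under concatenation up to a bounded error. The same holds for $c_0$, and hence for $f_q=\eta^{-1}(c_q-c_0)$.

If $H$ generates $\phi$, then $f_q(H)$ lies between the minimum and the maximum of $q$ on $\Br(\phi)$. In particular $f_q(H)=0$ when $\phi=\id$. It follows that the values of $f_q$ on two Hamiltonians generating the same map differ by a uniformly bounded amount. Choosing one Hamiltonian for each map, we get a quasimorphism on $\Ham(S)$. Let $\mu_q$ be its homogenization. Property 1) follows from (\ref{lip}) and (\ref{biinv}). Properties 2) and 3) follow from the bounds on $f_q$ just stated. \qed

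\subsection{Calabi quasimorphisms}
A homogeneous quasimorphism on $\Ham(S)$ is a {\em Calabi quasimorphism} if it agrees with the Calabi homomorphism on $\Ham_c(W)$ for every displaceable open set $W$. Entov and Polterovich \cite{EP1} constructed a Hofer-Lipschitz one.

\begin{Corollary}\label{calabi}
In the setting of Section \ref{appl}, let $\mathcal M$ be the linear span of the $\mu_q$, where $q\in\cQ$ has defect at most $1$. Then $\mathcal M$ is infinite-dimensional. Its elements are Hofer-Lipschitz, and they vanish on the stabilizer of every equator, on all maps of zero entropy, and on $\Ham_c(W)$ for every displaceable open set $W$.

In particular, the sum of the Entov--Polterovich quasimorphism and any element of $\mathcal M$ is a Hofer-Lipschitz Calabi quasimorphism.
\end{Corollary}

\begin{proof}
The Lipschitz property and the infinite dimension follow from parts 1) and 2) of Theorem \ref{extension}. Part 3) and Lemma \ref{length} 1) show that $\mu_q$ vanishes on the stabilizer of $E$. By conjugation invariance it vanishes on the stabilizer of any equator. Part 3), Lemma \ref{length} 2) and Yomdin's theorem give $|\mu_q(\psi)|\le3\,\htop(\psi)$.

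An element of $\Ham_c(W)$ is a finite product of commuting maps, each supported in a compact connected subsurface $\Sigma\subset W$. Let $\Sigma'$ be a Hamiltonian image of $\Sigma$ disjoint from $\Sigma$. Consider the component of $S\setminus\Sigma$ containing $\Sigma'$ and the component of $S\setminus\Sigma'$ containing $\Sigma$. These two open discs overlap and cover $S$, so one of them has area greater than $1/2$. Therefore $\Sigma$ misses some equator, and $\mu_q$ vanishes on each factor.
\end{proof}

\section{Appendix 1: Floer homology of $T$}

The count of discs below is contained in \cite{CHMSS}. We include the argument for completeness.

\subsection{Discs of Maslov index $2$}
Choose a point $p_0$ outside the discs, and an affine coordinate on $S$ in which $p_0=\infty$. For $0\le j\le k$ let $\Pi_j\subset X$ be the hyperplane of divisors containing $p_j$. These hyperplanes are in general position and miss $T$. Intersection numbers with them identify $\pi_2(X,T)$ with $\ZZ^{k+1}$. The standard basis is $\delta_0,\delta_1,\dots,\delta_k$, where $\delta_0$ is the class of a line minus $\delta_1+\dots+\delta_k$. The Maslov index is twice the sum of the coordinates.

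Use almost complex structures equal to $J_0$ near the hyperplanes. Then every non-constant holomorphic disc or sphere has non-negative coordinates, not all zero. Hence discs of index $2$ lie in the classes $\delta_j$, and they cannot bubble. Let $n_j\in\ZZ/2$ be the number of discs in the class $\delta_j$ through a generic point of $T$.

\begin{Lemma}
We have $n_j=1$ for all $j$.
\end{Lemma}

\begin{proof}
Shrink each $D_i$ inside itself, through discs containing $p_i$, to the round disc of small radius $r$ about $p_i$. The corresponding tori lie in $P$, so they are Lagrangian, and they miss the hyperplanes. By the preceding paragraph there is no bubbling along this family. So the numbers $n_j$ do not change.

Represent a point $x\in X\setminus\Pi_0$ by the monic polynomial $F(z)=\prod(z-x_i)$, and use the affine coordinates
$$
y_j=\frac{F(p_j)}{r\prod_{i\ne0,j}(p_j-p_i)},\qquad 1\le j\le k .
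$$
As $r\to0$, our torus converges smoothly in these coordinates to the Clifford torus $|y_1|=\dots=|y_k|=1$. Fix a small $r$, and compute $n_j$ with an almost complex structure close to $J_0$. A diffeomorphism close to the identity takes our torus to the Clifford torus. It takes this structure to one tamed by the Fubini--Study form of the coordinates $y$. So $n_j$ equals the corresponding count for the Clifford torus, which is $1$ by \cite{Cho}.
\end{proof}

\subsection{Proof of Proposition \ref{wide}}
The boundaries $\partial\delta_1,\dots,\partial\delta_k$ form a basis of $H_1(T)$, and $\partial\delta_0$ is minus their sum. Hence $\sum_j n_j\,\partial\delta_j=0$, and part 1) follows from \ref{tori}.

Set the Novikov variable equal to $1$. By \ref{tori}, the resulting algebra is a quotient of a Clifford algebra over $\ZZ/2$. The matrix of the polar form is the identity matrix plus the matrix of all ones. Its determinant $k+1$ is odd when $k$ is even, and the Clifford algebra is then simple. So the two-sided ideal generated by $a$ contains $e$, that is, $e=\sum u_i*a*v_i$. Split the $u_i,v_i$ into even and odd parts, keep the terms of the correct parity, and restore the powers of the Novikov variable. This gives part 2). \qed

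\section{Appendix 2: Results from monotone Floer theory}

Let $T$ be a closed connected monotone Lagrangian, of dimension $k$ and minimal Maslov number $2$, in a closed simply connected symplectic manifold $(X,\Omega)$. Coefficients are in $\ZZ/2$. For the first four subsections see \cite{Oh,BC1,LZ,Za}.

\subsection{The complex}
A capped chord of $K$ is a chord $x$ together with a half-disc $\hat x$ joining it to $T$, where cappings of equal area are identified. Its action is
$$
\cA_K(x)=\int_0^1K_t(x(t))\,dt-\int\hat x^*\Omega .
$$
The set of all actions, called the action spectrum, has measure zero. If $K$ is non-degenerate, the capped chords form a basis of a complex $CF_*(K)$, which is finite-dimensional in each degree. Its homology is identified with $QH_*(T)$, compatibly with continuation maps. Here $QH_*(T)$ is an associative algebra over $\Lambda=\ZZ/2[\lambda^{\pm1}]$, where $\deg\lambda=-2$, and its unit has degree $k$.

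\subsection{Continuation}
Let $u$ be a trajectory contributing to the coefficient of $y$ in the image of $x$ under the continuation map $CF(K)\to CF(K')$ of a linear homotopy. Then
\begin{equation}\label{cont}
\cE(u)\le\cA_K(x)-\cA_{K'}(y)+\int_0^1\max(K'_t-K_t)\,dt .
\end{equation}

\subsection{Product}
Let $K,K'$ vanish near $t=0,1$, and let $\delta>0$. For non-degenerate $K_1,K_2,K_3$ sufficiently close to $K$, $K'$, $K\#K'$, the product $*$ is induced by a chain map $CF(K_1)\otimes CF(K_2)\to CF(K_3)$. This map counts solutions $u$ of a Floer equation on a disc with three boundary punctures. At each point of the disc the Hamiltonian term is a linear combination of time slices of the given Hamiltonians, so it vanishes on any open subset of $X$ where they all do. A solution with inputs $x,y$ and output $z$ satisfies
\begin{equation}\label{prod}
\cE(u)\le\cA_{K_1}(x)+\cA_{K_2}(y)-\cA_{K_3}(z)+\delta .
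\end{equation}

\subsection{Duality}
Reversal of capped chords identifies $CF_*(K)$ with the dual of the complex $CF_{k-*}(\overline K)$. It changes the sign of the action.

\subsection{Tori}\label{tori}
Let $T$ be a torus; for what follows see \cite{BC1,BC2}. For a class $\alpha$ of Maslov index $2$, let $n_\alpha\in\ZZ/2$ count the holomorphic discs in this class through a generic point of $T$. This count is independent of the generic tame almost complex structure. Suppose that $\sum n_\alpha\,\partial\alpha=0$ in $H_1(T;\ZZ/2)$. Then $QH(T)\cong H_*(T)\otimes\Lambda$ as a module. As an algebra it is generated by a basis $t_1,\dots,t_k$ of $H_{k-1}(T)$. The squares $t_i*t_i$ are scalars, and
$$
t_i*t_j+t_j*t_i=\sum_\alpha n_\alpha\,(t_i\cdot\partial\alpha)(t_j\cdot\partial\alpha)\,\lambda\, e .
$$

\end{document}
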